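\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\pd}{\mathrm{pd}}

\title{An Euler characteristic criterion for the coherence of right-angled Coxeter groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the finite graphs $\Gamma$ for which all the finitely generated subgroups of the right-angled Coxeter group $C(\Gamma)$ are finitely presented. They are the graphs whose non-complete induced subgraphs have non-positive Euler characteristic, where a clique with $n$ vertices is counted with weight $(-1/2)^n$. There is no restriction on the dimension. A strict version of the inequality characterises local quasiconvexity. We also construct an algorithm that decides whether an arbitrary Coxeter group is coherent. The main ingredient is a local-to-global theorem: if the $k$th $\ell^2$-Betti number vanishes for the group and for the intersections of its hyperplanes, then it vanishes for every subgroup.
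\end{abstract}

\tableofcontents

\section{Introduction}

A right-angled Coxeter group is specified by a finite graph, and one would like to read the properties of its subgroups on this graph. Dani and Levcovitz \cite{DL} and Genevois \cite{Gen} did so for reflection subgroups and for embeddings between two-dimensional groups, and \cite{Gen} ends by asking what happens in higher dimensions. Here we allow arbitrary dimensions and arbitrary finitely generated subgroups. The first thing to know about such subgroups is whether they are finitely presented. A group is \emph{coherent} if this is always the case; see \cite{Wise} for a survey.

For a finite simplicial graph $\Gamma$, the group $C(\Gamma)$ is generated by one involution for each vertex, subject to the commutation of adjacent vertices. Its Euler characteristic is
$$\chi(\Gamma)= \sum_{\sigma} \left(-\frac12\right)^{|\sigma|} = 1- \frac{\#\text{vertices}}{2} + \frac{\#\text{edges}}{4} - \frac{\#\text{triangles}}{8}+ \cdots,$$
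where $\sigma$ runs over the cliques of $\Gamma$, including the empty one. Our main result is the following classification.

\begin{thm}\label{thm:RACG}
Let $\Gamma$ be a finite simplicial graph. The group $C(\Gamma)$ is coherent if and only if $\chi(\Lambda) \leq 0$ for every induced subgraph $\Lambda \subset \Gamma$ that is not a clique.
\end{thm}

For right-angled Artin groups, the corresponding classification is Droms' theorem \cite{Droms}. For Coxeter groups, sufficient conditions were found by McCammond and Wise \cite{MW}, and Jankiewicz and Wise \cite{JW} conjectured that the Euler characteristic governs coherence in dimension two. This was confirmed by Jaikin-Zapirain and Linton \cite{JZL} in one direction, and by Fisher, Linton and S\'anchez-Peralta \cite{FLS} in the other. These works contain the triangle-free case of Theorem~\ref{thm:RACG}. The two-dimensional arguments use that vanishing of the \emph{top-dimensional} $\ell^2$-Betti number passes to subgroups. In higher dimensions, vanishing of the second $\ell^2$-Betti number does not pass to subgroups, as $F_2 \times F_2 \times \Z$ shows. To our knowledge, no criterion on the graph was known there.

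Reflection subgroups are always quasiconvex \cite{DL,Gen}. The strict inequality tells us when all the finitely generated subgroups are.

\begin{thm}\label{thm:LQC}
Let $\Gamma$ be a finite simplicial graph. The group $C(\Gamma)$ is hyperbolic and locally quasiconvex if and only if $\chi(\Lambda)<0$ for every induced subgraph $\Lambda$ such that $C(\Lambda)$ is not virtually cyclic.
\end{thm}

Theorem~\ref{thm:RACG} does not extend word for word to other Coxeter groups (Example~\ref{ex:H5}). The general statement is as follows. Throughout the article, $b_k$ denotes the $k$th $\ell^2$-Betti number.

\begin{thm}\label{thm:Coxeter}
Let $(W,S)$ be a Coxeter system with $S$ finite. The following assertions are equivalent:
\begin{itemize}
\item[(i)] $W$ is coherent;
\item[(ii)] $b_2(\Norm_W(P))=0$ for every finite parabolic subgroup $P$, including $P=1$;
\item[(iii)] the centraliser of each $s \in S$ is coherent, and $\chi(\langle U \rangle) \leq 0$ for every $U \subset S$ generating an infinite subgroup.
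\end{itemize}
Moreover, there is an algorithm that decides from the Coxeter matrix whether $W$ is coherent.
\end{thm}

\paragraph{First step towards Theorem~\ref{thm:RACG}: characters dual to hyperplanes.} Kielak \cite{Kielak} showed that vanishing of $\ell^2$-homology for a virtually RFRS group produces finiteness properties for kernels of virtual maps to $\Z$. Fisher \cite{Fisher} used such maps to lower the cohomological dimension. We want to iterate this process, so we need to control the $\ell^2$-Betti numbers of the successive kernels. We show that the maps can be chosen dual to hyperplanes, and that for these maps a Mayer--Vietoris argument gives the required control.

\paragraph{Second step: from hyperplanes to subgroups.} Call \emph{wall subgroups} of a Coxeter group the normalisers of its finite parabolic subgroups. Call \emph{wall subgroups} of the fundamental group of a compact special cube complex the fundamental groups of the components of the intersections of hyperplanes. In both cases the whole group is included, and there are finitely many wall subgroups up to conjugacy.

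\begin{thm}\label{thm:Walls}
Let $G$ be a finitely generated Coxeter group or the fundamental group of a compact special cube complex, and let $k \geq 2$. If $b_k$ vanishes on the wall subgroups, then $b_j(H)=0$ for all $H \leq G$ and $j \geq k$. The group $G$ is coherent if and only if $b_2$ vanishes on its wall subgroups. For each $k$, the vanishing of $b_k$ on the wall subgroups is decidable.
\end{thm}

The wall subgroups of $C(\Gamma)$ are conjugate to the groups $\langle \sigma \rangle \times C(\mathrm{link}(\sigma))$, where $\sigma$ is a clique. So we get at once an obstruction for the embedding problem of \cite{Gen} that is available in all dimensions.

\begin{cor}
Let $\delta(\Gamma)$ be the least $d \geq 1$ such that $b_k(C(\mathrm{link}(\sigma)))=0$ for all $k>d$ and all cliques $\sigma$. Then $\delta(\Gamma)$ is computable. If a finite-index subgroup of $C(\Phi)$ embeds into $C(\Psi)$, then $\delta(\Phi) \leq \delta(\Psi)$.
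\end{cor}

\paragraph{Third step: reflections.} To replace $b_2$ with $\chi$, we need to get rid of $b_1$. We show that a subgroup with $b_1=0$ can be enlarged by reflections, keeping $b_1=0$, until it has finite index in a parabolic subgroup. It follows that a minimal incoherent right-angled Coxeter group has $\chi=b_2>0$.

\paragraph{Organisation of the article.} Section~\ref{s:prelim} collects preliminaries. Characters dual to hyperplanes are studied in Section~\ref{s:characters}, and the local-to-global argument occupies Section~\ref{s:subgroups}. The theorems above are deduced in Section~\ref{s:coherence}. We conclude with examples and questions.

\section{Cubical geometry and $\ell^2$-Betti numbers}\label{s:prelim}

\paragraph{Special actions.} We use the combinatorial metric on a CAT(0) cube complex $X$, and write $N(J)$ for the carrier of a hyperplane $J$. Two distinct hyperplanes are \emph{tangent} if their carriers meet but they are not transverse. We call an action of a group $G_0$ on $X$ \emph{special} if it is free, has finitely many orbits of hyperplanes, and has a special quotient in the sense of \cite{HW08}. The last condition means that one can choose a positive halfspace for each hyperplane, in a $G_0$-invariant way, so that:
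\begin{itemize}
\item[(S1)] two hyperplanes in the same orbit are never transverse;
\item[(S2)] tangent hyperplanes in the same orbit have nested positive halfspaces;
\item[(S3)] if $I$ and $J$ are tangent, then no translate of $I$ is transverse to $J$.
\end{itemize}
Then $G_0$ embeds into a right-angled Artin group \cite{HW08}. \emph{Until the end of Section~\ref{s:subgroups}, we fix a special action $G_0 \curvearrowright X$.}

Each orbit of hyperplanes is the edge set of a dual tree, on which $G_0$ acts without inversions. Let $T_1, \ldots, T_m$ be these trees. The distance in $X$ is the sum of the distances in the $T_i$. Hence a subgroup fixing a vertex in every $T_i$ has bounded orbits in $X$, and is trivial.

An isometry $g$ \emph{skewers} $J$ if some power of $g$ sends a halfspace of $J$ strictly into itself. For $g \in G_0$, this means that $J$ is an edge of the axis of $g$ in one of the trees. A finitely generated subgroup $G \leq G_0$ preserves in each $T_i$ a subtree, possibly a vertex, all of whose edges are skewered by elements of $G$.

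\paragraph{Coxeter groups.} We refer to \cite{Davis}. A \emph{parabolic subgroup} of $W$ is a conjugate of some $\langle U \rangle$ with $U \subset S$. Every subgroup is contained in a smallest parabolic subgroup, its \emph{parabolic closure}, and the parabolic closure of a finite subgroup is finite. If $P$ is finite, then $\Norm_W(P)$ acts properly and cocompactly on the non-empty convex subset $\Fix(P)$ of the Davis complex.

The walls of the Davis complex are also the hyperplanes of a CAT(0) cube complex \cite{NR}, with the same inclusions between halfspaces. A finite-index subgroup $G_0 \leq W$ acts specially on this complex \cite{HW10}. The stabiliser of a wall $J$ is the centraliser of the corresponding reflection $r_J$. For $W=C(\Gamma)$, the complex is the usual cube complex $X(\Gamma)$, whose hyperplanes are labelled by the vertices of $\Gamma$, and we take for $G_0$ the commutator subgroup.

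\paragraph{$\ell^2$-Betti numbers.} Being a subgroup of a right-angled Artin group, $G_0$ satisfies the strong Atiyah conjecture \cite{LOS}. So the division closure $D_H$ of $\Q H$ in the algebra of affiliated operators of $G_0$ is a skew field for every $H \leq G_0$. We use the following standard facts \cite{Luck,Kielak,OS}. Modules are left modules unless stated otherwise.
\begin{itemize}
\item[(L1)] Elements of $G_0$ in distinct cosets $Hg$ are left linearly independent over $D_H$. If $H' \lhd H$ has finite index, then a transversal is a basis of $D_H$ over $D_{H'}$.
\item[(L2)] We have $b_k(H)= \dim_{D_H} H_k(H;D_H)$. If $Z$ is a right $D_H$-vector space, then $H_k(H;Z)=Z \otimes_{D_H} H_k(H;D_H)$.
\item[(L3)] If $N \lhd H$, then $D_N$ and $H$ generate a crossed product $D_N \ast H/N \cong D_N \otimes_{\Q N} \Q H$. If $H/N$ is free abelian of finite rank, this is an Ore domain with field of fractions $D_H$.
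\end{itemize}
By Shapiro's lemma, $H_k(H;D_N \ast H/N)=H_k(N;D_N)$. Since Ore localisations are flat, we deduce:
\begin{itemize}
\item[(L4)] Let $H/N$ be free abelian of finite rank. If $b_k(N)=0$, or if $b_k(N)<\infty$ and $N \neq H$, then $b_k(H)=0$.
\end{itemize}
Finally, $b_k$ is multiplicative in the index, and its vanishing passes to directed unions. For a Coxeter group, $\chi= \sum_k (-1)^k b_k$, and $b_0=0$ if the group is infinite.

\begin{definition}
A group is \emph{$k$-thin} if $b_k$ vanishes on all its subgroups.
\end{definition}

Like coherence, this property is a commensurability invariant.

\section{Characters dual to hyperplanes}\label{s:characters}

\subsection{A residual chain}

Suppose that a finite-index subgroup $G_n \leq G_0$ has been defined. For $g \in G_n$, a path in $T_i$ from a vertex $x$ to $gx$ projects to a loop in the finite graph $G_n \backslash T_i$. This defines a morphism
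$$h_{n,i} : G_n \to H_1(G_n \backslash T_i;\Z),$$
which does not depend on $x$ and is trivial on vertex-stabilisers. Let $K_n$ be the intersection of the kernels of $h_{n,1}, \ldots, h_{n,m}$, and let $G_{n+1}$ be the intersection of the kernels of their reductions modulo $2$.

By induction, $G_n$ and $K_n$ are normal in $G_0$, we have $K_{n+1} \leq K_n \leq G_{n+1}$, and $G_n/K_n$ is free abelian of finite rank. Set $V_n= \mathrm{Hom}(G_n/K_n,\mathbb{R})$. For $p \leq n$, restriction embeds $V_p$ into $V_n$. By construction:
\begin{itemize}
\item[$(\ast)$] if $g \in G_{n+1}$ and $x$ is a vertex of $X$, then each $G_n$-orbit contains an even number of hyperplanes separating $x$ from $gx$.
\end{itemize}
The next lemma is a version of Agol's theorem that special groups are virtually RFRS \cite{Agol}.

\begin{lemma}\label{lem:residual}
The intersection of the $G_n$ is trivial.
\end{lemma}

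\begin{proof}
By $(\ast)$, it suffices to show that two distinct hyperplanes lie in distinct $G_n$-orbits for large $n$. If this fails, choose a counterexample $J \neq J'$ with $d(N(J),N(J'))$ minimal. For each $n$, fix $g_n \in G_{n+1}$ with $g_nJ=J'$, and fix a vertex $x \in N(J)$. A hyperplane separating $x$ from $g_nx$ is equal to $J$ or $J'$, or is transverse to one of them, or separates $J$ from $J'$.

Assume first that $J$ and $J'$ are tangent. By (S2), exactly one of them separates $x$ from $g_nx$. By (S1), no other hyperplane in their orbit does. This contradicts $(\ast)$.

Otherwise, some hyperplane $I$ separating $J$ from $J'$ is tangent to $J$. By $(\ast)$, there is a hyperplane $I' \neq I$ in the $G_n$-orbit of $I$ that separates $x$ from $g_nx$. By (S3), $I'$ is $J$ or $J'$ or separates them. There are finitely many such hyperplanes, so the same $I'$ occurs for infinitely many $n$, and $(I,I')$ is a counterexample. Every hyperplane separating $I$ from $I'$ separates $J$ from $J'$ and is distinct from $I$. This contradicts minimality.
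\end{proof}

\subsection{Expanding along a character}

This subsection adapts the main technical result of \cite{Kielak}; see also \cite{OS}, where iterated leading coefficients play the same role as below. We give a complete proof because it is essential for us that the character belongs to $V_n$.

Let $\theta \in V_n$. Consider the formal sums $\sum_a x_a$, indexed by $a \in \theta(G_n)$, where $x_a \in D_{\ker \theta}\, g_a$ with $\theta(g_a)=a$, and where only finitely many $x_a$ are non-zero below any given bound. They form a skew field, which contains $D_{G_n}$ by (L3). Thus every $x \in D_{G_n}$ has a \emph{$\theta$-expansion}, with \emph{components} $x_a$. The least $a$ with $x_a \neq 0$ is denoted by $v_\theta(x)$, and the corresponding component is the \emph{leading} one.

If $x \in D_H$ with $H \leq G_n$, then (L3) applied to $H$ shows that the components of $x$ lie in $D_H$, and depend only on the restriction of $\theta$ to $H$ up to a positive scalar. Also, for $x \neq 0$, the function $\theta \mapsto v_\theta(x)$ is continuous on $V_n$. Indeed, write $x=yz^{-1}$ with $y,z \in D_{K_n} \ast G_n/K_n$. Then $v_\theta(x)=v_\theta(y)-v_\theta(z)$, and by (L1) each term is the minimum of $\theta$ on a finite support.

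Let $A(\theta) \subset D_{G_n}$ be the subring of elements all of whose components lie in $\Q G_n$. For $H \leq G_0$, set
$$B(\theta)= \sum_{g \in G_0} A(\theta)g, \qquad R_H(\theta)= \{ x \in D_H \mid hx \in B(\theta) \text{ for all } h \in H \}.$$
Notice that $hx \in B(\theta)$ if and only if $hxh^{-1} \in B(\theta)$. Let $\rho_H(x)$ be the matrix of the right multiplication by $x$ on $D_H$, seen as a vector space over $D_{H \cap G_n}$ with a transversal as basis. By (L1), $x \in R_H(\theta)$ if and only if the entries of $\rho_H(x)$ lie in $A(\theta)$. So $R_H(\theta)$ is a ring containing $\Q H$. It also contains $D_H \cap R_{G_0}(\theta)$.

\begin{lemma}\label{lem:perturb}
Let $p \leq n$, $\varphi \in V_p$ and $\psi \in V_n$. For $\epsilon>0$, set $\theta= \varphi+\epsilon \psi \in V_n$.
\begin{itemize}
\item[(i)] We have $D_{K_p} \cap B(\theta)=D_{K_p} \cap B(\psi)$.
\item[(ii)] Let $z \in D_{G_p}$ satisfy $v_\varphi(z)>0$. For all small $\epsilon$, if $z \in R_{G_p}(\theta)$ then $(1-z)^{-1} \in R_{G_p}(\theta)$.
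\end{itemize}
\end{lemma}

\begin{proof}
An element of $D_{K_p}$ has coordinates in $D_{K_p \cap G_n}$ with respect to a suitable transversal, and $\theta= \epsilon\psi$ on $K_p \cap G_n$. This proves (i).

Write $y \in D_{G_p}$ as $\sum_q y_qq$, with $y_q \in D_{G_n}$ and $q$ in a transversal. The $\varphi$-components of $y_qq$ lie in $D_{G_n}q$, so there is no cancellation between distinct $q$, and $v_\varphi(y)= \min_q (v_\varphi(y_q)+\varphi(q))$. Hence $v_\varphi \geq j\,v_\varphi(z)-c$ on the entries of $\rho_{G_p}(z^j)$, for a constant $c$ independent of $j$. Fix $j$ making this bound positive. By continuity, $v_\theta$ is positive on these entries for small $\epsilon$. So the series $\sum_i \rho_{G_p}(z)^i$ converges in the field of $\theta$-expansions to $\rho_{G_p}((1-z)^{-1})$. If $z \in R_{G_p}(\theta)$, all the components of its entries lie in $\Q G_n$.
\end{proof}

\begin{prop}\label{prop:expand}
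For every finite subset $E \subset D_{G_0}$, there exist $n$ and $\theta \in V_n$ such that $E \subset R_{G_0}(\theta) \cap R_{G_0}(-\theta)$.
\end{prop}

\begin{proof}
A \emph{chain over $G_p$} is a sequence $Y_1, \ldots, Y_s$ of finite subsets of $D_{G_p} \backslash \{0\}$ such that each $Y_j$ lies in the ring generated by $\Q G_p$ and $Y_1^{-1}, \ldots, Y_{j-1}^{-1}$. A character $\theta \in V_n$, with $n \geq p$, \emph{solves} the chain if every $Y_j^{-1}$ lies in $R_{G_p}(\theta) \cap R_{G_p}(-\theta)$. As $D_{G_0}$ is a division closure, it suffices to show that every chain can be solved.

Fix a chain over $G_p$ and some $\varphi \in V_p$ with kernel $K_p$. For each $y \in Y_j$, write its leading components with respect to $\varphi$ and to $-\varphi$ in the form $cg$, with $c \in D_{K_p}$ and $g \in G_p$. Let $C_j$ be the finite set of the coefficients $c$ obtained in this way. Let $Y_j'$ be the set of the $qcq^{-1}$, where $c \in C_j$ and $q$ runs over a transversal of $G_{p+1}$ in $G_p$.

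\begin{claim}
The sequence $Y_1', \ldots, Y_s'$ is a chain over $G_{p+1}$.
\end{claim}

Let $O_j \subset D_{K_p}$ be the ring generated by $\Q K_p$ and the $G_p$-conjugates of $C_1^{-1}, \ldots, C_j^{-1}$. For each sign, the $\pm \varphi$-expansions whose components have the form $og$, with $o \in O_j$ and $g \in G_p$, form a ring containing $\Q G_p$. If $y \in Y_j$ has coefficients in $O_{j-1}$, then $C_j$ receives an element of $O_{j-1}$, and the geometric series shows that $y^{-1}$ has coefficients in $O_j$. By induction, $C_j \subset O_{j-1}$ for every $j$, hence $Y_j' \subset O_{j-1}$. Finally, $O_{j-1}$ lies in the ring generated by $\Q G_{p+1}$ and the inverses of $Y_1', \ldots, Y_{j-1}'$. This proves the claim.

\begin{claim}
If $\psi$ solves $Y_1', \ldots, Y_s'$, then $\theta= \varphi+\epsilon\psi$ solves $Y_1, \ldots, Y_s$ for all small $\epsilon>0$.
\end{claim}

Let $c \in C_j$. Every $G_p$-conjugate of $c^{-1}$ is a $G_{p+1}$-conjugate of the inverse of an element of $Y_j'$, so it lies in $D_{K_p} \cap B(\psi)$. By Lemma~\ref{lem:perturb}(i), $c^{-1} \in R_{G_p}(\theta)$. Now let $y \in Y_j$. By induction on $j$, we may assume that $y \in R_{G_p}(\theta)$. Write $y=cg(1-z)$, where $cg$ is the $\varphi$-leading component. Then $v_\varphi(z)>0$ and $z=1-g^{-1}c^{-1}y \in R_{G_p}(\theta)$. By Lemma~\ref{lem:perturb}(ii), $y^{-1}=(1-z)^{-1}g^{-1}c^{-1}$ belongs to $R_{G_p}(\theta)$ for small $\epsilon$. The same argument applies to $-\theta=-\varphi+\epsilon(-\psi)$. This proves the claim.

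\medskip
We conclude by induction on $s$, the empty chain being solved by $0$. We have $Y_1 \subset \Q G_p$. Consider the finitely many elements $ab^{-1}$, where $a \neq b$ belong to the support of the same element of $Y_1$. The corresponding elements for $Y_1'$ are conjugates of these and lie in $G_{p+1}$. As the $G_n$ are normal with trivial intersection, no such element is left after we iterate the construction sufficiently many times. The first set of the chain then consists of scalar multiples of group elements. It can be deleted, which decreases $s$.
\end{proof}

\subsection{Acyclic modules}

Let $H \leq G_0$. Recall that a module has \emph{type FP} if it has a finite resolution by finitely generated projective modules. We call a $\Q H$-module $L$ \emph{acyclic} if it is non-zero, has type FP, and satisfies $\Tor_\ast^{\Q H}(D_H,L)=0$.

\begin{definition}
An integer-valued character $\varphi \in V_n$ is \emph{adapted} to $L$ if it is non-zero on $H \cap G_n$ and if, for $N=H \cap \ker \varphi$, the $\Q N$-module $L$ has type FP with $\pd_{\Q N} L< \pd_{\Q H} L$.
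\end{definition}

\begin{prop}\label{prop:adapted}
Finitely many acyclic modules, over possibly different subgroups of $G_0$, always admit a common adapted character.
\end{prop}

The proof is the usual finite domination argument of Ranicki \cite{Ranicki}. For the drop in dimension, compare with \cite{Fisher,Fisher2}.

\begin{proof}
Let $L$ be one of the modules, over $\Q H$, and let $d= \pd_{\Q H}L$. Fix a resolution $(C_\ast,\partial)$ of $L$ by finitely generated free modules, and a chain contraction $s$ of $D_H \otimes C_\ast$. Apply Proposition~\ref{prop:expand} to the entries of $s$ in degrees $\leq d$, for all the modules simultaneously. We get some $\theta \in V_n$.

Set $H'=H \cap G_n$ and view $C_\ast$ as a complex of finitely generated free $\Q H'$-modules. The entries of $\rho_H(s)$ have $\pm\theta$-expansions with components in $D_{H'} \cap \Q G_n= \Q H'$. Truncating these expansions yields matrices $s^\pm$ over $\Q H'$ such that
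$$\partial s^\pm+s^\pm \partial=1-u^\pm \quad \text{in degrees} \leq d,$$
where $\pm\theta$ is positive on the support of $u^\pm$. These are finitely many strict inequalities, so we can replace $\theta$ with an integer-valued $\varphi \in V_n$. If $\varphi$ vanished on $H'$, we would have $u^+=0$ and hence $L=0$. So $H'=N \rtimes \langle t \rangle$ with $\varphi(t)>0$.

Let $Z$ be a right $\Q N$-module. Let $Z^\infty= \prod_{j \in \Z} Zt^j$, and let $Z^+$ and $Z^-$ consist of the series whose supports are bounded below and above respectively. There is a natural exact sequence of right $\Q H'$-modules
$$0 \to Z \otimes_{\Q N} \Q H' \to Z^+ \oplus Z^- \to Z^\infty \to 0.$$
In degrees $\leq d$, the map $1-u^\pm$ is invertible on $Z^\pm \otimes C_\ast$, commutes with $\partial$, and sends cycles to boundaries. So $\Tor_i^{\Q H'}(Z^\pm,L)=0$ for $i \leq d$, hence for all $i$. Consequently,
$$\Tor_i^{\Q N}(Z,L) \cong \Tor_{i+1}^{\Q H'}(Z^\infty,L),$$
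naturally in $Z$. The right-hand side commutes with direct products in $Z$ and vanishes for $i \geq d$. By the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bieri}, $L$ has type $\mathrm{FP}_\infty$ over $\Q N$. Its projective dimension therefore equals its flat dimension, which is less than $d$.
\end{proof}

\section{From hyperplanes to subgroups}\label{s:subgroups}

\subsection{Kernels of adapted characters}

Let $M$ be a finitely generated $\Q H$-module. Elements of $M$ that form a basis of $D_H \otimes M$ freely generate a submodule of $M$. We call it a \emph{full} free submodule.

\begin{lemma}\label{lem:split}
Let $F \subset M$ be a full free submodule and let $N \leq H$. Assume that $M=M_0+F$ for a finitely generated $\Q N$-submodule $M_0$. Then any $\Q N$-basis of $F$ has a finite subset such that, if $F_0$ is its span and $F_1$ is the span of its complement,
$$M=(M_0+F_0) \oplus F_1 \quad \text{and} \quad (M_0+F_0)/F_0 \cong M/F.$$
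\end{lemma}

\begin{proof}
By (L1), $D_N \otimes_{\Q N} F$ injects into $D_H \otimes_{\Q H} F=D_H \otimes_{\Q H} M$, hence into $D_N \otimes_{\Q N} M$. It meets the image of $D_N \otimes_{\Q N} M_0$ in a finite-dimensional subspace, which involves only finitely many basis elements. Let $F_0$ be their $\Q N$-span. Then $M_0 \cap F \subset F_0$, and both assertions follow.
\end{proof}

The next statement describes kernels in a way reminiscent of the work of Feighn and Handel \cite{FH} and Linton \cite{Linton} on mapping tori of free groups.

\begin{prop}\label{prop:kernel}
Let $K \leq G_0$ be non-trivial and finitely generated. There is an acyclic $\Q K$-module $L_K$ such that, whenever $\varphi \in V_n$ is adapted to $L_K$, the group $N=K \cap \ker\varphi$ is a free product of finitely many finitely generated groups and a free group. Moreover, if $N$ is coherent then $K$ is finitely presented.
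\end{prop}

\begin{proof}
Fix a finite generating set of $K$ and the associated Cayley graph. The boundary $g(s-1)$ of an edge $(g,gs)$ lies in the augmentation ideal $M \subset \Q K$, and these boundaries span $M$. Choose some generators $s$ such that the corresponding elements $s-1$ form a basis of a full free submodule $F \subset M$. Let $E_0$ be the set of edges labelled by these generators.

We have $D_K \otimes M/F=0$. So, if $M/F$ has $r$ generators, there are $r$ relations between them that are independent over $D_K$. Thus $M/F$ is a quotient of the cokernel of a square matrix that is invertible over $D_K$. Let $L_K$ be the direct sum of this cokernel and $\Q K/\Q K(g-1)$, for some $g \neq 1$. This module is acyclic.

Let $\varphi$ be adapted to $L_K$. Then $M/F$ is generated over $\Q N$ by the boundaries of a finite set $E_1$ of edges outside $E_0$. Let $\mathcal{C}$ be the graph with vertex set $K$ and edge set $E_0 \cup NE_1$. Representatives of the $N$-orbits in $E_0$ give a $\Q N$-basis of $F$. So Lemma~\ref{lem:split} provides an $N$-invariant subgraph $\Delta \subset \mathcal{C}$, made of all the vertices, of $NE_1$, and of finitely many orbits in $E_0$, with the following property. If $M_1$ is spanned by the boundaries of the edges of $\Delta$, then the remaining edges of $\mathcal{C}$ give a $\Q$-basis of $M/M_1$.

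Now $\Q K/M_1$ is the vector space on the components of $\Delta$, and $M/M_1$ is the kernel of its augmentation. Hence collapsing each component of $\Delta$ turns $\mathcal{C}$ into a tree. The group $N$ acts on this tree with trivial edge-stabilisers. Only finitely many orbits of components contain an edge, and the stabiliser of each component acts on it freely and cocompactly. This proves the first assertion.

Assume that $N$ is coherent, so that these stabilisers are finitely presented. Write $K'=K \cap G_n=N \rtimes \langle t \rangle$. The group $K'$ acts freely and cocompactly on the connected graph with edge set $E_0 \cup K'E_1$. Attach finitely many $K'$-orbits of $2$-cells to this graph so that:
\begin{itemize}
\item every loop in $\Delta$ becomes null-homotopic;
\item for each $e \in E_1$, the edges $te$ and $t^{-1}e$ become homotopic, relative to their endpoints, to paths in $\mathcal{C}$.
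\end{itemize}
As $N$ is normal in $K'$ and $E_0$ is $K'$-invariant, an induction on $|j|$ shows that every edge of $t^jNE_1$ is homotopic to a path in $\mathcal{C}$. Loops in $\mathcal{C}$ are null-homotopic, because $\mathcal{C}$ is a tree of components of $\Delta$. So the complex is simply connected, and $K'$ and $K$ are finitely presented.
\end{proof}

By Grushko's theorem, we can write $N$ as the free product of a free group and of finitely generated groups $P_1, \ldots, P_r$ that are non-cyclic and freely indecomposable.

\begin{cor}\label{cor:factors}
With this notation:
\begin{itemize}
\item[(i)] each $P_j$ lies in a finitely generated subgroup $Q_j \leq K$ with $b_1(Q_j)=0$;
\item[(ii)] if $b_2(K) \neq 0$, then $b_2(P_j)= \infty$ for some $j$.
\end{itemize}
In particular, every coherent subgroup of $G_0$ is $2$-thin.
\end{cor}

\begin{proof}
By Kurosh's theorem, $K \cap G_n$ permutes the $N$-conjugacy classes of the $P_j$. So $P_j$ is normalised by an element $g$ with $\varphi(g) \neq 0$, and $Q_j=P_j \rtimes \langle g \rangle$ has $b_1=0$ by (L4). Next, $b_2(N)= \sum_j b_2(P_j)$, and if this number is finite then $b_2(K)=0$ by (L4). The last assertion follows, since finitely presented groups have finite $b_2$.
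\end{proof}

The discovery that $b_2$ obstructs coherence for RFRS groups is due to Fisher, Linton and S\'anchez-Peralta \cite{FLS}.

\subsection{Cutting along hyperplanes}

If $H$ acts on a tree without inversions and $Z$ is a right $\Q H$-module, there is a Mayer--Vietoris sequence
$$\bigoplus_e H_k(H_e;Z) \to \bigoplus_v H_k(H_v;Z) \to H_k(H;Z) \to \bigoplus_e H_{k-1}(H_e;Z),$$
where $v$ and $e$ run over representatives of the orbits of vertices and edges.

\begin{lemma}\label{lem:up}
Let $G \leq G_0$ preserve a subtree of each $T_i$, with $k$-thin edge-stabilisers. Then $G$ is $(k+1)$-thin. In particular, a $k$-thin subgroup of $G_0$ is $j$-thin for all $j \geq k$.
\end{lemma}

\begin{proof}
Let $H \leq G$ satisfy $b_{k+1}(H) \neq 0$. By Mayer--Vietoris, the same holds for some vertex-stabiliser of $H$ in the first subtree. Repeating with the other subtrees, we find a subgroup with $b_{k+1} \neq 0$ that fixes a vertex in every $T_i$. But such a subgroup is trivial.
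\end{proof}

The following observation is the reason for using characters dual to hyperplanes.

\begin{lemma}\label{lem:tree}
Let $H \leq G_0$ act on a tree without inversions. Assume that $b_k$ vanishes on $H$ and on the edge-stabilisers. If $N \lhd H$ contains all the vertex-stabilisers, then $b_k(N)=0$.
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence with coefficients in $D_H$ shows that $b_k(H_v)=0$ for every vertex $v$. Let $Z=D_N \ast H/N \subset D_H$. As $N$ contains the stabilisers, $Z$ is a right vector subspace of $D_H$ over each $D_{H_v}$ and each $D_{H_e}$. By (L2), $H_k(H_v;Z)=0$, and $H_{k-1}(H_e;Z)$ injects into $H_{k-1}(H_e;D_H)$. So the composition
$$H_k(N;D_N)=H_k(H;Z) \to \bigoplus_e H_{k-1}(H_e;Z) \to \bigoplus_e H_{k-1}(H_e;D_H)$$
is injective. It factors through $H_k(H;D_H)$, which is zero.
\end{proof}

\subsection{The local-to-global theorem}

\begin{thm}\label{thm:local}
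Let $G \leq G_0$ be of type FP over $\Q$, and let $k \geq 2$. Assume that $b_k(G)=0$, and that $\mathrm{stab}_G(J)$ is $k$-thin for every hyperplane $J$ skewered by an element of $G$. Then $G$ is $k$-thin. If $k=2$, then $G$ is coherent.
\end{thm}

\begin{proof}
As $G$ is finitely generated, it preserves subtrees $T_i' \subset T_i$ with $k$-thin edge-stabilisers. Let $\mathcal{N}$ be the set of the subgroups of $G$ that contain $G \cap K_n$ for some $n$.

\begin{claim}\label{claim:vanish}
We have $b_j(H)=0$ for all $H \in \mathcal{N}$ and $j \geq k$.
\end{claim}

For $j>k$, this follows from Lemma~\ref{lem:up}. For $j=k$, start from $b_k(G \cap G_n)=0$ and intersect successively with the kernels of $h_{n,1}, \ldots, h_{n,m}$. At the $i$th step, Lemma~\ref{lem:tree} applies to the action on $T_i'$. We obtain $b_k(G \cap K_n)=0$. If $G \cap K_n \leq H \leq G$, then $b_k(H \cap G_n)=0$ by (L4), and the claim follows.

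\medskip
Say that $H \in \mathcal{N}$ has \emph{excess at most $d$} if there is an exact sequence of $\Q H$-modules
$$0 \to M \oplus \Phi \to \Phi_{k-2} \to \cdots \to \Phi_0 \to \Q \to 0,$$
where $\Phi$ and the $\Phi_i$ are free, of any rank, and $M$ has type FP with $\pd\, M \leq d$. The group $G$ has finite excess. We prove by induction on $d$ that every such $H$ is $k$-thin, and coherent if $k=2$.

If $d=0$, then $H$ has rational cohomological dimension at most $k-1$, so it is $k$-thin. If $k=2$, it is free \cite{Dunwoody}, because it is torsion-free.

Let $d \geq 1$. Choose a full free submodule $F \subset M$ and set $L=M/F$. If $L=0$, then $H$ has excess $0$. Otherwise, $L$ is acyclic with $\pd\, L \leq d$, because
$$\Tor_i^{\Q H}(D_H,M)=H_{i+k-1}(H;D_H)=0 \quad \text{for } i \geq 1$$
by Claim~\ref{claim:vanish}. Let $K \leq H$ be non-trivial and finitely generated. By Proposition~\ref{prop:adapted}, some $\varphi \in V_n$ is adapted to both $L$ and $L_K$. The group $N=H \cap \ker\varphi$ belongs to $\mathcal{N}$.

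By Lemma~\ref{lem:split}, $M=M_1 \oplus F_1$ over $\Q N$, where $F_1$ is free and $M_1$ is an extension of $L$ by a finitely generated free module. So $M_1$ has type FP and projective dimension at most $d-1$. Restricting the exact sequence above, we see that $N$ has excess at most $d-1$. By induction, $b_k(K \cap N)=0$, hence $b_k(K)=0$ by (L4). If $k=2$, then $K \cap N$ is coherent by induction, so $K$ is finitely presented by Proposition~\ref{prop:kernel}. As $K$ is arbitrary, the induction is complete.
\end{proof}

\section{The coherence problem}\label{s:coherence}

\subsection{Wall subgroups}

We prove Theorem~\ref{thm:Walls}, except for its last sentence, which is the subject of Section~\ref{s:algo}. If $G$ is coherent, then it is $2$-thin by Corollary~\ref{cor:factors}. Conversely, assume that $b_k$ vanishes on the wall subgroups. We show that Theorem~\ref{thm:local} applies to a finite-index subgroup of each of them, and so of $G$. Together with Lemma~\ref{lem:up}, this gives the desired conclusions.

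First, let $G=G_0$ act specially and cocompactly on $X$. For a possibly empty family $\sigma$ of pairwise transverse hyperplanes, let $G_\sigma$ be the intersection of their stabilisers. These are the wall subgroups. The group $G_\sigma$ acts freely and cocompactly on the convex set $\bigcap_{I \in \sigma} I$, so it has type FP. If an element of $G_\sigma$ skewers $J$, then this set has points on both sides of $J$. So $J$ is transverse to all the members of $\sigma$, and its stabiliser in $G_\sigma$ is $G_{\sigma \cup \{J\}}$. We conclude by decreasing induction on $|\sigma|$.

Next, let $G=W$ be a Coxeter group. For a finite parabolic subgroup $P$, set $G_P=G_0 \cap \Norm_W(P)$. This group acts freely and cocompactly on $\Fix(P)$, so it has type FP. If an element of $G_P$ skewers a wall $J$, then $\Fix(P)$ has points strictly on both sides of $J$. Hence $r_J \notin P$, and $\Fix(P)$ meets $J$. So the parabolic closure $P^+$ of $\langle P,r_J \rangle$ is finite and strictly larger than $P$. The stabiliser of $J$ in $G_P$ normalises $P$ and centralises $r_J$, so it lies in $G_{P^+}$. We conclude by decreasing induction on $|P|$. \qed

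\subsection{Adding reflections}

From now on, $W$ is a finitely generated Coxeter group and $G_0$ is the subgroup fixed in Section~\ref{s:prelim}.

\begin{prop}\label{prop:rigid}
Let $Q \leq G_0$ be finitely generated and non-cyclic. If $b_1(Q)=0$, then the parabolic closure of $Q$ also has $b_1=0$.
\end{prop}

\begin{proof}
We may assume that the parabolic closure is $W$. The only properties of $G_0$ used below pass to its intersection with a parabolic subgroup: it is torsion-free, has finite index, and acts without inversions on the trees dual to its orbits of walls. By Zorn's lemma, choose $H \leq W$ maximal among the subgroups that contain $Q$ and have $b_1=0$.

\begin{claim}\label{claim:reflection}
If an element of $H$ skewers a wall $J$, then $r_J \in H$.
\end{claim}

The group $H_0=H \cap G_0$ is torsion-free and non-cyclic. A non-trivial free product of torsion-free groups has $b_1 \geq 1$, so $H_0$ does not split over the trivial group. The edge $J$ lies on the axis of an element of $H_0$ in one of the dual trees, so its stabiliser in $H_0$ is infinite. This stabiliser commutes with $r_J$, hence $H \cap r_JHr_J$ is infinite. By \cite[Theorem 5.6]{PT}, if a group is generated by elements $g$ such that $H \cap gHg^{-1}$ is infinite, then its first $\ell^2$-Betti number is at most $b_1(H)$. So $b_1(\langle H,r_J \rangle)=0$, and the claim follows by maximality.

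\medskip
Assume first that $W=C(\Gamma)$. For a vertex $v$ of $\Gamma$, the hyperplanes labelled by $v$ are dual to a tree whose vertex-stabilisers are proper parabolic subgroups. The group $Q$ acts on this tree without inversions and fixes no vertex, so one of its elements skewers a hyperplane labelled by $v$. Hence we can choose, for each $v$, a hyperplane $J_v$ labelled by $v$ whose reflection $r_v$ lies in $H$. Choose these hyperplanes and a vertex $x$ of $X(\Gamma)$ so as to minimise
$$\sum_v d(x,N(J_v)).$$
We shorten this sum by a reflection, as in \cite{Gen}. Suppose that $x \notin N(J_v)$ for some $v$. Let $[x,x']$ be the first edge of a shortest path from $x$ to $N(J_v)$, and let $I$ be the dual hyperplane. By minimality, $x'$ is farther than $x$ from some $N(J_u)$. Thus $I$ separates $J_u$ from $J_v$, and $r_vr_u$ skewers $I$. By Claim~\ref{claim:reflection}, $r_I \in H$. So we may replace $J_v$ with $r_IJ_v$. But $d(x,N(r_IJ_v))=d(x',N(J_v))$, which contradicts minimality.

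Therefore $x$ belongs to every $N(J_v)$, so that $r_v=xvx^{-1}$ for every $v$. We conclude that $H=W$.

For a general Coxeter group, we use two known facts. First, every subgroup $Q$ contains an element $g$ whose parabolic closure has finite index in that of $Q$ \cite[Corollary 2.17]{CM}. Second, the reflections along the walls skewered by $g$ generate a finite-index subgroup of the parabolic closure of $g$; see \cite[Section 5.8]{Krammer} and \cite[Section 2]{CM}. By Claim~\ref{claim:reflection}, $H$ has finite index in $W$, so $b_1(W)=0$.
\end{proof}

\subsection{Euler characteristics}

\begin{proof}[Proof of the equivalences in Theorem~\ref{thm:Coxeter}]
The equivalence of (i) and (ii) is part of Theorem~\ref{thm:Walls}. If $W$ is coherent, then it is $j$-thin for all $j \geq 2$. So $\chi=-b_1 \leq 0$ for its infinite parabolic subgroups, and (iii) holds.

Assume that (iii) holds but that $W$ is incoherent. The stabilisers of walls are coherent, hence $2$-thin by Corollary~\ref{cor:factors}. By Lemma~\ref{lem:up}, $W$ is $j$-thin for all $j \geq 3$. By Theorem~\ref{thm:local}, $b_2(G_0) \neq 0$. So Corollary~\ref{cor:factors} provides a finitely generated subgroup $Q \leq G_0$ that is not $2$-thin and has $b_1(Q)=0$.

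Let $P$ be the parabolic closure of $Q$. It is infinite, and $b_1(P)=0$ by Proposition~\ref{prop:rigid}. The group $P \cap G_0$ has type FP and is not $2$-thin, while its wall stabilisers are $2$-thin. So $b_2(P) \neq 0$ by Theorem~\ref{thm:local}. Hence $\chi(P)=b_2(P)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RACG}]
The group $C(\Lambda)$ is infinite exactly when $\Lambda$ is not a clique, so the condition is necessary by Theorem~\ref{thm:Coxeter}. For the converse, argue by induction on the number of vertices. The centraliser of a vertex $v$ is $\langle v \rangle \times C(\mathrm{link}(v))$, which is coherent by induction. So assertion (iii) of Theorem~\ref{thm:Coxeter} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LQC}]
Either condition implies that $C(\Gamma)$ is coherent. For the first one, this is because quasiconvex subgroups of hyperbolic groups are finitely presented. For the second one, it follows from Theorem~\ref{thm:RACG}, since two-ended groups have $\chi=0$. So we may assume that $\chi(\Lambda)=-b_1(C(\Lambda))$ whenever $C(\Lambda)$ is infinite.

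Suppose that $b_1(C(\Lambda))=0$ for some $C(\Lambda)$ that is not virtually cyclic. By Kielak's theorem \cite{Kielak}, a finite-index subgroup of $C(\Lambda)$ maps onto $\Z$ with finitely generated kernel, and this kernel is infinite. In a hyperbolic group, an infinite quasiconvex subgroup has finite index in its normaliser. So $C(\Gamma)$ cannot be hyperbolic and locally quasiconvex.

Conversely, suppose that there is no such $\Lambda$, and that $C(\Gamma)$ is infinite. By Proposition~\ref{prop:rigid}, every finitely generated subgroup of $G_0$ with $b_1=0$ is cyclic. Apply Corollary~\ref{cor:factors}(i) to $K=G_0$: there is no factor $P_j$, so some $G_n$ is free-by-$\Z$. Moreover, $G_n$ contains no mapping torus of a non-trivial finitely generated free group, since such a group is non-cyclic and has $b_1=0$ \cite{Luck}. By a theorem of Linton \cite[Corollary 1.2]{Linton}, a finitely generated mapping torus of a free group with this property is hyperbolic and locally quasiconvex. The same then holds for $C(\Gamma)$.
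\end{proof}

\subsection{The algorithm}\label{s:algo}

It remains to decide whether $b_k$ vanishes on the wall subgroups. The method for computing von Neumann dimensions is known; see for instance \cite{Grabowski}.

Let $\mathcal{Z}$ be the disjoint union of the sets $\Fix(P)$, where $P$ runs over all the finite parabolic subgroups of $W$. We use the simplicial structure of the Davis complex, whose vertices are the cosets of the finite subgroups $\langle U \rangle$. The group $W$ acts properly and cocompactly on $\mathcal{Z}$. The $k$th $\ell^2$-Betti number $\beta$ of this action is the sum of the numbers $b_k(\Norm_W(P))$ over the conjugacy classes of such $P$. So we need to decide whether $\beta=0$.

An orbit of simplices of $\mathcal{Z}$ is given by a chain $U_0 \subsetneq \cdots \subsetneq U_p$ of subsets of $S$ generating finite groups, together with a conjugacy class of parabolic subgroups of $\langle U_0 \rangle$. Hence the rational chain complex of $\mathcal{Z}$ is an explicit complex of finitely generated projective $\Q W$-modules. Take its Laplacian in degree $k$, extend it by the identity to a free module, and clear denominators. We get a positive $r \times r$ matrix $\Delta$ over $\Z W$ with $\dim \ker \Delta= \beta$, and we can compute an integer $c \geq 2$ bounding its norm.

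As $W$ is residually finite, the spectral measure $\mu$ of $\Delta$ satisfies $\int_{(0,c]} \log \lambda \, d\mu \geq 0$ \cite[Chapter 13]{Luck}. Therefore $\mu((0,\epsilon]) \leq r \log c/\log(1/\epsilon)$ for $0<\epsilon<1$, and
$$0 \leq \mathrm{tr}\left( (1-\Delta/c)^j \right)- \beta \leq \frac{r \log c}{\log(1/\epsilon)}+r(1-\epsilon/c)^j.$$
The trace is a rational number, computable from the solution to the word problem. So we can compute $\beta$ to any prescribed precision.

Finally, the entries of the Tits representation are algebraic integers, so restriction of scalars gives an explicit embedding $W \leq \mathrm{GL}_d(\Z)$. The congruence subgroup of level $3$ satisfies the strong Atiyah conjecture by Farkas and Linnell \cite{FL}. Hence $|\mathrm{GL}_d(\Z/3\Z)| \cdot \beta$ is an integer, and a sufficiently precise approximation determines $\beta$.

For a compact special cube complex, the components of the intersections of hyperplanes are explicit finite aspherical complexes. Their fundamental groups embed explicitly into right-angled Artin groups, and their $\ell^2$-Betti numbers are integers. So the same computation applies. This completes the proofs of Theorems~\ref{thm:Coxeter} and~\ref{thm:Walls}. \qed

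\section{Concluding remarks and open problems}

When the links are understood, Theorem~\ref{thm:Walls} reduces coherence to the computation of a single number.

\begin{ex}
Let $\Gamma$ be the one-skeleton of a flag triangulation of the $3$-sphere, with $f_0$ vertices and $f_1$ edges. By Davis and Okun \cite{DO}, $b_2$ vanishes for the links of the non-empty cliques, and
$$b_2(C(\Gamma))= \chi(\Gamma)= \frac{f_1-5f_0+16}{16}.$$
So $C(\Gamma)$ is coherent if and only if $f_1=5f_0-16$, that is, exactly in the equality case of the Charney--Davis inequality.
\end{ex}

The condition on centralisers cannot be removed from Theorem~\ref{thm:Coxeter}(iii).

\begin{ex}\label{ex:H5}
Let $W$ be the reflection group of a Coxeter simplex of finite volume in $\mathbb{H}^5$. Its proper parabolic subgroups are finite or affine, and $\chi(W)=0$ because the dimension is odd. So all the infinite parabolic subgroups have $\chi=0$. However, the centraliser of a reflection is virtually a lattice of $\mathbb{H}^4$. It has $b_2>0$, so $W$ is incoherent.
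\end{ex}

The criterion of Theorem~\ref{thm:RACG} involves exponentially many subgraphs.

\begin{question}
Can the coherence of $C(\Gamma)$ be decided in polynomial time? Can the graphs satisfying the criterion be generated from simple pieces, as chordal graphs are generated from cliques?
\end{question}

For a general Coxeter group, our algorithm goes through $\ell^2$-Betti numbers. The reason is that a wall of $\Fix(P)$ need not correspond to a reflection in $\Norm_W(P)$, so that the proof of Proposition~\ref{prop:rigid} does not apply to normalisers.

\begin{question}
Is the coherence of an arbitrary Coxeter group detected by the Euler characteristics of the normalisers of finite parabolic subgroups inside parabolic subgroups?
\end{question}

\end{document}
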